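\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\EHF}{E_{\mathrm{HF}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\title{Exponential Approximation Rates of Nucleus-Centred\\
Gaussian Basis Sets for Molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

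\begin{abstract}
We prove exponential convergence in $H^1(\R^3)$ for the standard discretization of
quantum chemistry, spherical Gaussians centred at the nuclei, for any number and
arrangement of nuclei. One explicit sequence of even-tempered basis sets, with angular
momenta $\ell\le X$ and $O(X^3)$ functions per nucleus, approximates every one-electron
bound state and every Hartree--Fock solution with negative orbital energies with error
$O(e^{-cX})$. In terms of the number $n$ of basis functions the error is
$O(\exp(-cn^{1/3}))$. For neutral molecules and positive ions, the discrete
Hartree--Fock ground state energies and the discrete minimizers converge at such a
rate, with no assumption of uniqueness or nondegeneracy. Exponential convergence of
these discretizations has long been observed and is used for extrapolation, but to our
knowledge it had been proved only for one-centre problems. The proof emulates a tensor
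product $hp$ approximation on geometric layers by Gaussians. It rests on two regularity
estimates that hold both at the nuclei and at infinity. The exponent $1/3$ is optimal
for the function class that these estimates define.

\medskip\noindent
\textbf{Keywords:} Gaussian basis sets, Hartree--Fock equations, exponential
convergence, analytic regularity, $hp$ approximation

\smallskip\noindent
\textbf{Subject Classification:} 35Q40, 41A25, 41A30, 65N25, 81V55
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Most electronic structure calculations for molecules expand the orbitals in Gaussian
functions attached to the nuclei. The method goes back to Boys \cite{Boys}; see
\cite{FR,Dunning,HJO} for the basis sets in use. For the Hartree--Fock energy, the
discretization error is observed to fall exponentially with the largest angular
momentum in the basis, and this law is routinely used to extrapolate to the basis set
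limit \cite{Feller,Jensen,Halkier}.

A proof of such a law requires an approximation rate for the exact orbitals, which have
a cusp at every nucleus and extend to infinity. Completeness, and hence convergence
without a rate, is well understood \cite{KB,Shaw}. Kutzelnigg \cite{Kutzelnigg} and
Braess \cite{Braess} proved root-exponential rates for the ground state of hydrogen.
Bachmayr, Chen and Schneider \cite{BCS} extended this analysis to excited states, and
gave algebraic rates for Hermite-type Gaussians. The exponential estimates start from a
Laplace integral that represents a radial function by Gaussians with one centre, and no
such formula is available for an orbital of a molecule. Scholz and Yserentant \cite{SY}
treat molecules, and even the many-electron wave function, but their rates are
algebraic and their Gaussians are anisotropic with free centres. For other
architectures, exponential rates on bounded domains follow from the weighted
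analyticity of the orbitals \cite{MM20}: $hp$ finite elements with $n$ unknowns reach
$\exp(-cn^{1/4})$, cf.\ \cite{MM19}, and ReLU networks with $n$ weights reach
$\exp(-cn^{1/7})$ \cite{MOPS}. To our knowledge, it has remained open whether
nucleus-centred Gaussians converge faster than algebraically for any molecule, even for
$\mathrm{H}_2^+$.

We show here that they converge exponentially, for all molecules, in the one-electron
and Hartree--Fock models.

\subsection{Contribution}

Let $R_1,\dots,R_M\in\R^3$ be the positions of the nuclei and let $S_{\ell m}$ be the
real solid harmonics. For $X\in\N$ we consider the space
\begin{equation}\label{eq:GX}
\cG_X=\spn\Big\{S_{\ell m}(x-R_a)\,e^{-\alpha|x-R_a|^2}:\
a\le M,\ |m|\le\ell\le X,\ \alpha=Xe^{k/X},\ k\in\Z,\
|k|\le\tfrac{X^2}{\ell+1}\Big\}.
\end{equation}
The exponents form a geometric sequence, so the basis is even-tempered, and they do not
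depend on the molecule. The paper has three main results.
\begin{enumerate}
\item
In Theorem \ref{thm:main} we prove that $\cG_X$ approximates a class of weighted
analytic functions on $\R^3$ with $H^1$ error $Ce^{-cX}$. Since
$n=\dim\cG_X\le4M(X+1)^3$, the error is at most $C\exp(-cn^{1/3})$. By Proposition
\ref{prop:width}, no sequence of linear spaces has a better exponent on this class,
already for one nucleus.
\item
In Theorem \ref{thm:reg} we show that the class contains the solutions of a family of
Coulomb systems. The family includes the one-electron equation and the Hartree--Fock
equations with negative orbital energies. Two estimates are proved. The first gives a
radius of analyticity proportional to the distance from the nuclei, up to infinity. The
second shows that high angular momenta are suppressed both close to a nucleus and far
from the molecule.
\item
In Theorem \ref{thm:HF} we deduce exponential convergence of the Hartree--Fock method
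in $\cG_X$, for energies and for orbitals. The only hypothesis is that the number of
electrons is less than the total nuclear charge plus one. The ground state may be
degenerate.
\end{enumerate}

\subsection{Gaussian approximation of weighted analytic function classes}

The plan of the proof is taken from the work of Marcati, Opschoor, Petersen and Schwab
on ReLU networks \cite{MOPS}. They approximate a weighted analytic function by tensor
product polynomials on a geometric mesh, emulate the $hp$ shape functions in the target
architecture, and combine several singularities by a partition of unity. We carry this
out for Gaussians whose centres cannot be moved.

The elements are replaced by overlapping dyadic shells around the nuclei. For accuracy
$e^{-L}$, the local space on a shell is a tensor product of radial polynomials of degree
$O(L)$ and spherical harmonics, multiplied by one Gaussian of matching width. Its radial
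polynomial factors are then emulated by $O(L)$ pure Gaussians with nearby exponents,
through interpolation of the generating function of the Laguerre polynomials. This step
plays the role that the multiplication network has in \cite{MOPS}.

Weighted analyticity alone leads to $O(L)$ shells with $O(L^3)$ functions each, which is
the usual $hp$ count. The angular estimate allows the degree of the harmonics to drop to
$O(L/|j|)$ on the shell of radius $2^j$. The sum of $L\,(L/j)^2$ over $j$ is $O(L^3)$,
and this accounts for the exponent $1/3$ and for the range of $k$ in \eqref{eq:GX}.

Parts of the regularity theory are known. On bounded sets, weighted analyticity of
Hartree--Fock orbitals is due to Maday and Marcati \cite{MM20}. Near a nucleus, the
angular estimate for these orbitals also follows from the structure theorem of Fournais,
M.~and T.~Hoffmann-Ostenhof and S{\o}rensen \cite{FHHS}. Analyticity in cones at
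infinity was proved for semilinear equations with analytic coefficients by Cappiello and
Nicola \cite{CN}. We give direct proofs of everything we need, using the nested balls of
Morrey and Nirenberg \cite{MN}, majorants, and the maximum principle.

\subsection{Outline}

Section \ref{sec:setting} defines the function class and states the $hp$ approximation
result, which is proved in Appendix \ref{app:hp}. Section \ref{sec:calc} contains the
emulation step, and Section \ref{sec:rates} the approximation theorem and its
optimality. Section \ref{sec:appl} treats the electronic structure models; the
regularity proofs are in Appendix \ref{app:reg}. Section \ref{sec:concl} summarizes the
results and their limits.

\section{Setting and functional spaces}\label{sec:setting}

\subsection{Notation}

The points $R_1,\dots,R_M$ are distinct and fixed, and $\varrho(x)=\min_a|x-R_a|$.
Multi-indices are denoted by $\nu\in\N_0^3$, and $B_r$ is the closed ball of radius $r$
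about the origin. Function spaces are over $\R^3$ unless a domain is indicated. The
positive constants $C,c$ may change from line to line.

Let $Y_{\ell m}$, $|m|\le\ell$, be a real orthonormal basis of the spherical harmonics
of degree $\ell$, and $S_{\ell m}(x)=|x|^\ell Y_{\ell m}(x/|x|)$. We write $\Pi_\ell$
for the orthogonal projection of $L^2(\Sph)$ onto these harmonics. It acts on functions
on $\R^3$ sphere by sphere, and $\Pi_{>q}=\sum_{\ell>q}\Pi_\ell$.

\subsection{Weighted analytic classes with angular decay}

\begin{definition}
Let $A\ge1$. The class $\cJ_A$ consists of the real functions $u$, smooth on
$\{\varrho>0\}$, for which there is $K\ge0$ with
\begin{align}
|\partial^\nu u(x)|&\le K A^{|\nu|}\,|\nu|!\,\varrho(x)^{-|\nu|}e^{-\varrho(x)/A}
&&(\nu\in\N_0^3,\ \varrho(x)>0),\label{eq:A1}\\
\|\Pi_\ell\,u(R_a+r\,\cdot)\|_{L^2(\Sph)}&\le K\big(A\min\{r,1/r\}\big)^{\ell/2}
&&(a\le M,\ \ell\in\N_0,\ r>0).\label{eq:A2}
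\end{align}
The least such $K$ is denoted by $\|u\|_A$.
\end{definition}

The function $1/\varrho$ is locally square integrable, and isolated points are removable
for $H^1$. Hence $\cJ_A\subset H^1$ and $\|u\|_{H^1}\le C\|u\|_A$.

\subsection{Approximation of weighted analytic functions on geometric layers}

For $L,p\in\N$ and $0\le q\le p$, the reference space with radial degree $p$ and
angular degree $q$ is
\[
W(L,p,q)=\spn\big\{|y|^{2k}S_{\ell m}(y)\,e^{-L|y|^2/2}:\
|m|\le\ell\le q,\ k\in\N_0,\ 2k+\ell\le p\big\}.
\]

\begin{theorem}\label{thm:hp}
Let $A\ge1$. There are $\gamma\in\N$ and $C_*>0$, depending only on $A$ and the
positions of the nuclei, with the following property. For $L\in\N$ and $p=\gamma L$
there is a family of at most $C_*L$ triples $(a_\iota,\rho_\iota,q_\iota)$ with
$a_\iota\in\{1,\dots,M\}$ and
\begin{equation}\label{eq:layers}
0<\rho_\iota\le C_*L,\qquad 0\le q_\iota\le p,\qquad
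(q_\iota+1)(1+|\log\rho_\iota|)\le C_*L,
\end{equation}
such that for each $u\in\cJ_A$ there are $w_\iota\in W(L,p,q_\iota)$ with
$\|w_\iota\|_{L^2}\le C_*\|u\|_A$ and
\[
\Big\|u-\sum_\iota w_\iota\Big(\frac{\cdot-R_{a_\iota}}{\rho_\iota}\Big)\Big\|_{H^1}
\le C_*e^{-L/2}\|u\|_A .
\]
\end{theorem}

The proof is given in Appendix \ref{app:hp}.

\section{Basic calculus of Gaussian basis sets}\label{sec:calc}

\subsection{Even-tempered exponents and scaling}

The exponents of angular momentum $\ell\le X$ in \eqref{eq:GX} are the numbers
$\alpha=Xe^{k/X}$, $k\in\Z$, with
\begin{equation}\label{eq:window}
(\ell+1)\,|\log(\alpha/X)|\le X .
\end{equation}
Therefore
\begin{equation}\label{eq:count}
\dim\cG_X\le M\sum_{\ell=0}^X(2\ell+1)\Big(\frac{2X^2}{\ell+1}+1\Big)\le4M(X+1)^3 .
\end{equation}
The substitution $y=(x-R_a)/\rho$ turns $S_{\ell m}(y)e^{-\alpha|y|^2}$ into a multiple
of the Gaussian with centre $R_a$ and exponent $\alpha/\rho^2$. For $g\in H^1$,
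\begin{equation}\label{eq:scale}
\|g((\cdot-R_a)/\rho)\|_{H^1}\le(1+\rho)^{3/2}\|g\|_{H^1}.
\end{equation}

\subsection{Emulation of radial polynomial factors}

\begin{proposition}\label{prop:emul}
Let $L,p\in\N$ and $0\le q\le p$. For each $\ell\le q$, let $\mathcal E_\ell$ be any set
of $2p$ distinct numbers in $[\frac L2e^{-1/10},\frac L2e^{1/10}]$. Then for every
$w\in W(L,p,q)$ there is
\[
g\in\spn\{S_{\ell m}(y)e^{-\alpha|y|^2}:\ |m|\le\ell\le q,\ \alpha\in\mathcal E_\ell\}
\]
with $\|w-g\|_{H^1}\le C\sqrt L\,e^{-p}\|w\|_{L^2}$. The constant $C$ is absolute.
\end{proposition}

\begin{proof}
We work in the variable $z=\sqrt L\,y$. Returning to $y$ costs at most the factor
$\sqrt L$ in the ratio of the $H^1$ and $L^2$ norms. Fix $\ell,m$, let
$\mathsf L_k^{(\ell+1/2)}$ be the Laguerre polynomials, and put
\[
f_k(z)=\mathsf L_k^{(\ell+1/2)}(|z|^2)\,S_{\ell m}(z)\,e^{-|z|^2/2}.
\]
These are orthogonal eigenfunctions of $-\Delta+|z|^2$ with eigenvalues $4k+2\ell+3$,
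and $\|f_k\|_{L^2}^2=\Gamma(k+\ell+\frac32)/(2\,k!)$; see \cite[\S5.1]{Szego} for the
Laguerre identities used here. Consequently
\begin{equation}\label{eq:norms}
1\le\frac{\|f_k\|_{L^2}^2}{\|f_0\|_{L^2}^2}\le\binom{k+\ell+1}{k}\le2^{k+\ell+1},
\qquad
\|f_k\|_{H^1}^2\le(4k+2\ell+4)\|f_k\|_{L^2}^2 .
\end{equation}
The generating function of the Laguerre polynomials gives
\[
G(t):=\sum_{k\ge0}t^kf_k
=(1-t)^{-\ell-3/2}\,S_{\ell m}(z)\exp\Big(-\frac{1+t}{1-t}\,\frac{|z|^2}2\Big).
\]
By \eqref{eq:norms}, $G$ is holomorphic in $|t|<2^{-1/2}$ with values in $H^1$, and
$\|G(t)\|_{H^1}\le C2^\ell\|f_0\|_{L^2}$ on $|t|=1/2$.

An exponent $\alpha\in\mathcal E_\ell$ corresponds to the node
$t_\alpha=(2\alpha-L)/(2\alpha+L)$, in the sense that $G(t_\alpha)$ is a multiple of
$S_{\ell m}(y)e^{-\alpha|y|^2}$. We have $|t_\alpha|\le\tanh(1/20)<1/20$. Let $I(t)$ be
the polynomial of degree less than $2p$ that interpolates $G$ at these nodes. Hermite's
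formula reads
\[
G(t)-I(t)=\frac1{2\pi i}\oint_{|s|=1/2}\
\prod_{\alpha\in\mathcal E_\ell}\frac{t-t_\alpha}{s-t_\alpha}\;\frac{G(s)}{s-t}\,ds .
\]
For $|t|=1/20$, each factor of the product has modulus at most $2/9$. Let $g_k$ be the
coefficient of $t^k$ in $I$. It is a real linear combination of the $G(t_\alpha)$. If
$2k+\ell\le p$, Cauchy's estimate on $|t|=1/20$ yields
\[
\|f_k-g_k\|_{H^1}\le C\,20^k\,2^\ell\,(2/9)^{2p}\|f_0\|_{L^2}
\le C\,(2/9)^p\|f_k\|_{L^2},
\]
because $20^k2^\ell\le(9/2)^{2k+\ell}$. As $k,\ell,m$ vary, the $f_k$ form an orthogonal
basis of $W(L,p,q)$ with at most $(p+1)^3$ elements. Expand $w$ in this basis and
replace each $f_k$ by $g_k$. The Cauchy--Schwarz inequality and
$(p+1)^{3/2}(2/9)^p\le Ce^{-p}$ complete the proof.
\end{proof}

\section{Exponential approximation rates by Gaussian basis sets}\label{sec:rates}

\subsection{Emulation of functions with singularities at the nuclei}

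\begin{theorem}\label{thm:main}
Let $A\ge1$. There are $C,c>0$, depending only on $A$ and the positions of the nuclei,
such that for all $u\in\cJ_A$ and $X\in\N$
\[
\inf_{g\in\cG_X}\|u-g\|_{H^1(\R^3)}\le Ce^{-cX}\|u\|_A .
\]
In particular, the error is at most $C\exp(-c'n^{1/3})\|u\|_A$, where $n=\dim\cG_X$ and
$c'>0$ has the same dependence.
\end{theorem}

\begin{proof}
Take $\gamma,C_*$ from Theorem \ref{thm:hp}, and fix $Q\ge10\gamma$ so large that
$C_*(2+\log4Q)\le Q$. For $X<Q$ we take $g=0$. For $X\ge Q$ let $L=\lfloor X/Q\rfloor$,
so that $X/(2Q)\le L\le X/Q$, and apply Theorem \ref{thm:hp} with $p=\gamma L$.

Fix $\iota$, and let $I_\iota$ be the interval with endpoints
$e^{\pm1/10}L/(2\rho_\iota^2)$. It contains at least $\lfloor X/5\rfloor\ge2p$ numbers of
the form $Xe^{k/X}$. For $\alpha\in I_\iota$,
\[
|\log(\alpha/X)|\le2|\log\rho_\iota|+\log4Q+\tfrac1{10}
\le(2+\log4Q)(1+|\log\rho_\iota|).
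\]
By \eqref{eq:layers}, for all $\ell\le q_\iota$ we obtain
$(\ell+1)|\log(\alpha/X)|\le C_*L(2+\log4Q)\le X$. This is \eqref{eq:window}. Also
$q_\iota\le p\le X$. Thus $2p$ exponents from $I_\iota$ are available in $\cG_X$ for every
$\ell\le q_\iota$.

Multiply these exponents by $\rho_\iota^2$ and apply Proposition \ref{prop:emul} to
$w_\iota$. This gives $g_\iota$ with $g_\iota((\cdot-R_{a_\iota})/\rho_\iota)\in\cG_X$
and $\|w_\iota-g_\iota\|_{H^1}\le C\sqrt Le^{-p}\|u\|_A$. Let $g$ be the sum of the
rescaled $g_\iota$. There are at most $C_*L$ terms, so \eqref{eq:scale} and
\eqref{eq:layers} give
\[
\|u-g\|_{H^1}\le C\big(e^{-L/2}+L^3e^{-p}\big)\|u\|_A\le Ce^{-X/(4Q)}\|u\|_A .
\]
The last assertion follows from \eqref{eq:count}.
\end{proof}

\begin{remark}
The geometric progression is not essential. The proof works for any sets of exponents
that have at least $\lfloor X/5\rfloor$ points in each interval $[\alpha,e^{1/5}\alpha]$
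contained in the range \eqref{eq:window}.
\end{remark}

\subsection{Optimality of the exponent}

\begin{proposition}\label{prop:width}
Let $M=1$ and $A\ge16$. For every subspace $\cG\subset H^1$ of dimension $n\ge1$ there is
$u\in\cJ_A$ with $\|u\|_A\le1$ and
$\inf_{g\in\cG}\|u-g\|_{L^2}\ge\exp(-Cn^{1/3})$. The constant $C$ is absolute.
\end{proposition}

\begin{proof}
Let $R_1=0$ and $p=\lceil2n^{1/3}\rceil$. The polynomials of degree at most $p$ form a
space of dimension greater than $n$. Hence one of them, $P$, makes $f=Pe^{-p|x|^2}$
orthogonal to $\cG$ in $L^2$, with $\|f\|_{L^2}=1$. It suffices to show
$\|f\|_A\le C^p$.

We have $\|P\|_{L^2(B_1)}\le e^p$. Expansion in Legendre polynomials on
$[-\frac12,\frac12]^3$ shows that the moduli of the monomial coefficients of $P$ sum to
at most $C^p$. For complex $z$ with $|z-x|\le|x|/8$ we have
$\operatorname{Re}(z\cdot z)\ge\frac34|x|^2$, and so $|f(z)|\le C^pe^{-|x|}$. Cauchy's
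estimates on the polydisc of radius $|x|/16$ give \eqref{eq:A1} with $K=C^p$. The
projection $\Pi_\ell$ annihilates monomials of degree less than $\ell$. Thus
$\Pi_\ell f=0$ for $\ell>p$, while for $\ell\le p$
\[
\|\Pi_\ell f(r\,\cdot)\|_{L^2(\Sph)}\le C^pr^\ell(1+r)^pe^{-pr^2}
\le \tilde C^{\,p}\min\{r,1/r\}^{\ell/2}.\qedhere
\]
\end{proof}

\section{Exponential rates for solution classes of electronic structure models}
\label{sec:appl}

Let $V(x)=-\sum_aZ_a/|x-R_a|$ with charges $Z_a>0$. We consider real functions
$\varphi_1,\dots,\varphi_N\in H^1(\R^3)$ that solve, in the weak sense,
\begin{equation}\label{eq:system}
(-\Delta+V+\kappa_i^2)\varphi_i+\sum_{j,k,l=1}^Nb_{ijkl}\,U_{kl}\,\varphi_j=0,
\qquad U_{kl}=\frac1{|\cdot|}*(\varphi_k\varphi_l),
\qquad i=1,\dots,N.
\end{equation}
Here $\kappa_i>0$, and the $b_{ijkl}$ are arbitrary real constants.

\subsection{Regularity and approximation of the orbitals}

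\begin{theorem}\label{thm:reg}
For every solution of \eqref{eq:system} there is $A\ge1$ such that
$\varphi_1,\dots,\varphi_N\in\cJ_A$.
\end{theorem}

The proof is given in Appendix \ref{app:reg}. Together with Theorem \ref{thm:main} it
yields the following.

\begin{corollary}\label{cor:orb}
For every solution of \eqref{eq:system} there are $C,c>0$ such that
\[
\inf_{g\in\cG_X}\|\varphi_i-g\|_{H^1(\R^3)}\le Ce^{-cX}
\qquad(i=1,\dots,N,\ X\in\N).
\]
\end{corollary}

\begin{remark}
Complex orbitals with spin are covered, since the real and imaginary parts of their spin
components solve a system of the form \eqref{eq:system}. The orbital equations of
multiconfiguration methods \cite{Lewin} have the form
$\mathsf G(-\Delta+V)\varphi+\mathsf W\varphi+\mathsf K\varphi=0$, where $\mathsf G$ and
$\mathsf K$ are constant symmetric matrices and the entries of $\mathsf W$ are linear
combinations of the $U_{kl}$. If $\mathsf G$ and $\mathsf K$ are positive definite,
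diagonalizing $\mathsf G^{-1}\mathsf K$ leads to \eqref{eq:system}. Corollary
\ref{cor:orb} then applies to these orbitals too.
\end{remark}

\subsection{One-electron molecules}

\begin{corollary}
Let $\lambda_k<0$ be the $k$-th eigenvalue of $-\Delta+V$, counted with multiplicity, and
let $\lambda_k^X$ be the $k$-th Ritz value in $\cG_X$. There are $C,c>0$ such that
$0\le\lambda_k^X-\lambda_k\le Ce^{-cX}$ for all large $X$.
\end{corollary}

\begin{proof}
Choose real orthonormal eigenfunctions for $\lambda_1,\dots,\lambda_k$. Each solves
\eqref{eq:system} with $N=1$ and $b_{1111}=0$. The Gram matrix and the energy matrix of
their approximants from Corollary \ref{cor:orb} differ by $O(e^{-cX})$ from the identity
and from $\operatorname{diag}(\lambda_1,\dots,\lambda_k)$. The min-max principle gives
the claim.
\end{proof}

\subsection{Hartree--Fock model}

We use real orbitals and suppress spin. Let $\cS$ be the set of $L^2$-orthonormal
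$N$-tuples in $(H^1)^N$, and
\[
E(\psi)=\sum_i\int\big(|\nabla\psi_i|^2+V\psi_i^2\big)
+\frac12\sum_{i,j}\iint
\frac{\psi_i(x)^2\psi_j(y)^2-\psi_i(x)\psi_j(x)\psi_i(y)\psi_j(y)}{|x-y|}\,dx\,dy .
\]
This is a continuous polynomial on $(H^1)^N$. Let $\EHF=\inf_\cS E$, and let $\cM$ be the
set of minimizers. We use two results of Lieb and Simon \cite{LS} and Lions \cite{Lions},
valid for $N<\sum_aZ_a+1$. First, every minimizing sequence is relatively compact in
$(H^1)^N$; in particular $\cM$ is nonempty and compact. Second, after an orthogonal
mixing of its orbitals, every minimizer solves \eqref{eq:system} with
$b_{ijkl}=\delta_{ij}\delta_{kl}-\delta_{ik}\delta_{jl}$ and $\kappa_i>0$. We call such a
minimizer canonical.

\begin{theorem}\label{thm:HF}
Let $N<\sum_aZ_a+1$. There are $C,c>0$ such that, for all large $X$, every minimizer
$\psi^X$ of $E$ on $\cS\cap\cG_X^N$ satisfies
\[
0\le E(\psi^X)-\EHF\le Ce^{-cX},\qquad \dist_{H^1}(\psi^X,\cM)\le Ce^{-cX}.
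\]
\end{theorem}

\begin{proof}
\emph{Energy.} Let $\varphi\in\cM$ be canonical, and let $g\in\cG_X^N$ approximate it as
in Corollary \ref{cor:orb}. The Gram matrix $\mathsf S$ of $g$ is
$\mathrm{Id}+O(e^{-cX})$. For large $X$, therefore,
$\mathsf S^{-1/2}g\in\cS\cap\cG_X^N$ lies within $Ce^{-cX}$ of $\varphi$. The set
$\cS\cap\cG_X^N$ is compact and $E$ is locally Lipschitz, so $\psi^X$ exists and the
first estimate holds.

\emph{Orbitals.} By the first estimate and the compactness of minimizing sequences,
$\dist(\psi^X,\cM)\to0$ uniformly in the choice of $\psi^X$. Since $\cM$ is compact, it
suffices to show that each $\varphi\in\cM$ has a neighbourhood in $\cS$ on which, for
some $s\ge2$,
\begin{equation}\label{eq:loj}
\dist_{H^1}(\psi,\cM)\le C\,(E(\psi)-\EHF)^{1/s}.
\end{equation}
We use the finite-dimensional reduction of Simon \cite{Simon}. By orthogonal invariance
we may assume that $\varphi$ is canonical. Near $\varphi$, the manifold $\cS$ is an
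analytic graph over its tangent space $T$. Let $F$ denote $E-\EHF$ in this chart, so
that $F\ge0=F(0)$.

The functional $\mathcal L(\psi)=E(\psi)+\sum_i\kappa_i^2\|\psi_i\|_{L^2}^2$ is stationary
at $\varphi$ and differs from $E$ by a constant on $\cS$. Hence $F''(0)$ is the
restriction of $\mathcal L''(\varphi)$ to $T$. The quadratic form $\mathcal L''(\varphi)$
is the sum of the coercive form
$2\sum_i(\|\nabla h_i\|_{L^2}^2+\kappa_i^2\|h_i\|_{L^2}^2)$ and a linear combination of
\[
\int Vh_i^2,\qquad \int U_{kl}h_ih_j,\qquad
\iint\frac{(\varphi_kh_i)(x)\,(\varphi_lh_j)(y)}{|x-y|}\,dx\,dy .
\]
These forms are compact on $H^1$. For the first two this holds because $V$ and $U_{kl}$
are locally square integrable and vanish at infinity. For the third, $\varphi_k$ is
bounded and decays exponentially, so $h\mapsto\varphi_kh$ is compact from $H^1$ to
$L^{6/5}$, and the Hardy--Littlewood--Sobolev inequality applies. Thus
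$T=T_0\oplus T_1$, where $T_0=\ker F''(0)$ is finite-dimensional and $F''(0)$ is coercive
on $T_1$.

The analytic implicit function theorem gives, for small $y\in T_0$, a critical point
$h(y)\in T_1$ of $F(y+\cdot)|_{T_1}$ that depends analytically on $y$, with $h(0)=0$.
Put $f(y)=F(y+h(y))\ge0$. By Taylor's formula,
\[
F(y+h)\ge f(y)+c\|h-h(y)\|_{H^1}^2\qquad\text{for small }y\in T_0,\ h\in T_1 .
\]
{\L}ojasiewicz's inequality \cite{Loj} for the real analytic function $f$ states that
$f(y)\ge c\dist(y,f^{-1}(0))^s$ near $0$, for some $s\ge2$. The points $y+h(y)$ with
$f(y)=0$ represent elements of $\cM$. Since the chart and $y\mapsto h(y)$ are Lipschitz,
\eqref{eq:loj} follows.
\end{proof}

\section{Conclusions and extensions}\label{sec:concl}

\subsection{Principal mathematical results}

The even-tempered spaces \eqref{eq:GX} approximate one-electron and Hartree--Fock
orbitals of arbitrary molecules, on all of $\R^3$, with an error that decays
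exponentially in the largest angular momentum. The same holds for the ground state
energies and orbitals that are computed in these spaces. In terms of the dimension the
rate is $\exp(-cn^{1/3})$. The proof also prescribes how to distribute the exponents:
their logarithmic spacing should be of order $1/X$, and their logarithmic range for
angular momentum $\ell$ of order $X/(\ell+1)$.

\subsection{Extensions and future work}

The constants depend on the molecule and are not meant to be sharp. We have not studied
the conditioning of the Galerkin matrices. The results concern the sequence $\cG_X$ and
say nothing quantitative about a particular tabulated basis set. Proposition
\ref{prop:width} is a statement about the class $\cJ_A$; we prove no lower bound for an
individual molecule.

Kohn--Sham models with a local density approximation are not covered. Their potentials
are not analytic where the density vanishes, so an estimate such as \eqref{eq:A1} would
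require control of the complex zeros of the density at large distances. Any model whose
orbitals can be placed in $\cJ_A$ inherits the rate of Theorem \ref{thm:main}.

\appendix

\section{Tensor product $hp$ approximation}\label{app:hp}

\subsection{Local projector}

\begin{lemma}\label{lem:local}
Let $\Lambda\ge1$, $\gamma=\lceil30\Lambda^2\rceil$, $L\in\N$ and $p=\gamma L$. Let
$v\in C^\infty(\R^3)$ be supported in $B_2$, with
\begin{equation}\label{eq:vbound}
|\partial^\nu v|\le K(\Lambda L)^{|\nu|}\qquad(|\nu|\le2L).
\end{equation}
For $0\le q\le p$, let $w$ be the $L^2$-orthogonal projection of $v$ onto $W(L,p,q)$.
Then
\[
\|v-w\|_{H^1}\le CL\big(Ke^{-L}+\|\Pi_{>q}v\|_{L^2}\big),
\]
where $C$ depends only on $\Lambda$. The last term can be omitted if $q=p$.
\end{lemma}

\begin{proof}
The oscillator $\mathsf H=-L^{-1}\Delta+L|y|^2$ has the eigenvalues $2n+3$, $n\in\N_0$,
and $\|f\|_{H^1}^2\le2L\langle\mathsf Hf,f\rangle$. Its eigenfunctions with $n\le p$ span
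the polynomials of degree at most $p$ times $e^{-L|y|^2/2}$, which is the space
$W(L,p,p)$. Let $\mathsf P$ be the orthogonal projection onto this space.

Suppose that $f$ is supported in $B_2$ and that
$|\partial^\nu f|\le K'(\Lambda L)^{|\nu|}$ for $|\nu|\le k$, where $2\le k\le2L$. By the
Leibniz rule, for $|\nu|\le k-2$,
\[
|\partial^\nu\mathsf Hf|\le K'(\Lambda L)^{|\nu|}
\Big(3\Lambda^2L+L\Big(4+\frac{4|\nu|}{\Lambda L}+\frac{|\nu|^2}{\Lambda^2L^2}\Big)\Big)
\le19\Lambda^2L\,K'(\Lambda L)^{|\nu|}.
\]
Applying this $L$ times gives $\|\mathsf H^Lv\|_{L^2}\le CK(19\Lambda^2L)^L$. Since
$19\Lambda^2L/(2p)\le19/60<1/e$, the spectral theorem yields
\[
\|v-\mathsf Pv\|_{H^1}^2\le2L\,(2p)^{1-2L}\|\mathsf H^Lv\|_{L^2}^2\le CL^2K^2e^{-2L}.
\]
The projection $\mathsf P$ commutes with every $\Pi_\ell$, so
$\mathsf Pv-w=\mathsf P\Pi_{>q}v$. This vanishes for $q=p$, and in general its squared
$H^1$ norm is at most $2L(2p+3)\|\Pi_{>q}v\|_{L^2}^2$.
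\end{proof}

\subsection{Geometric partition of unity}

We use the cut-off functions of Ehrenpreis; see \cite[\S1.4]{Hormander}. Let $\theta$ be
the convolution of the indicator function of $B_{3/2}$ with $2L$ copies of a fixed
nonnegative radial mollifier, scaled to be supported in $B_{1/(4L)}$. Then $\theta$ is
smooth and radial, $0\le\theta\le1$, $\theta=1$ on $B_1$, and $\theta$ is supported in
$B_2$. Placing each derivative on a different copy shows that
\[
|\partial^\nu\theta|\le(C_0L)^{|\nu|}\qquad(|\nu|\le2L),
\]
with an absolute constant $C_0$. Write $\theta_{a,\rho}(x)=\theta((x-R_a)/\rho)$.

Let $\delta\in(0,1]$ be at most a quarter of the least distance between two nuclei. Let
$D=4(1+\max_a|R_a-R_1|)$, and let $J$ be the least integer $J\ge0$ with $2^JD\ge4AL$.
The following functions sum to $1$:
\begin{itemize}
\item the \emph{shells} $\theta_{a,\rho}-\theta_{a,\rho/2}$, for every $a$ with
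$\rho=2^{-j}\delta$, $0\le j<3L$, and for $a=1$ with $\rho=2^jD$, $1\le j\le J$;
\item the \emph{middle piece} $\theta_{1,D}-\sum_a\theta_{a,\delta}$, to which we assign
$a=1$ and $\rho=D$;
\item the \emph{remainders} $\theta_{a,2^{-3L}\delta}$, $a\le M$, and
$1-\theta_{1,2^JD}$.
\end{itemize}
A shell is radial about $R_a$ and supported in $\rho/2\le|x-R_a|\le2\rho$, where
$\varrho\ge\rho/4$. The middle piece is supported in $|x-R_1|\le2D$ and vanishes where
$\varrho\le\delta$.

\subsection{Proof of Theorem \ref{thm:hp}}

Let $\|u\|_A=1$. All constants below depend only on $A$ and the positions of the nuclei.

\emph{Remainders.} By \eqref{eq:A1}, $|u|\le1$ and $|\nabla u|\le A/\varrho$. With
$\rho=2^{-3L}\delta$ this gives
$\|\theta_{a,\rho}u\|_{H^1}\le CL\rho^{1/2}\le CLe^{-L}$. For $r=|x-R_1|\ge2^JD$ we have
$\varrho\ge r/2$, and hence $|u|+|\nabla u|\le Ce^{-r/(2A)}$. Since $2^JD\ge4AL$, it
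follows that $\|(1-\theta_{1,2^JD})u\|_{H^1}\le CLe^{-L}$.

\emph{Local estimates.} Let $\iota$ enumerate the shells and the middle piece. There are
at most $CL$ of them, and their radii satisfy $\rho\le CL$ and
$\lambda:=|\log\rho|\le CL$. For such a piece $\zeta$, put $v(y)=(\zeta u)(R_a+\rho y)$.
This function is smooth and supported in $B_2$. On the support of $\zeta$ we have
$\rho/\varrho\le C$, and $|\nu|!\le(2L)^{|\nu|}$ for $|\nu|\le2L$. Thus \eqref{eq:A1} and
the Leibniz rule give \eqref{eq:vbound} with $K$ and $\Lambda$ independent of $L$ and
$\iota$. Take $\gamma$ and $p$ from Lemma \ref{lem:local}.

\emph{Angular degrees.} Put $\lambda_0=2\log(2A)+2+\log D$. If $\lambda\le\lambda_0$,
which includes the middle piece, we take $q=p$. Otherwise $\zeta$ is a shell, and we take
$q=\lfloor4L/\lambda\rfloor\le p$. In this case $\zeta$ is radial, and on its support
$r=|x-R_a|$ satisfies $A\min\{r,1/r\}\le2Ae^{-\lambda}\le e^{-\lambda/2}\le e^{-1}$. So
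\eqref{eq:A2} gives
\[
\|\Pi_{>q}v\|_{L^2}^2\le C\sum_{\ell>q}e^{-\lambda\ell/2}\le Ce^{-\lambda(q+1)/2}
\le Ce^{-2L}.
\]
In both cases $(q+1)(1+\lambda)\le CL$, which proves \eqref{eq:layers}.

\emph{Summation.} Let $w_\iota$ be the projection of $v$ from Lemma \ref{lem:local}. Then
$\|w_\iota\|_{L^2}\le\|v\|_{L^2}\le C$ and $\|v-w_\iota\|_{H^1}\le CLe^{-L}$. By
\eqref{eq:scale}, the total error, including the remainders, is at most
$CL^{7/2}e^{-L}\le Ce^{-L/2}$. \qed

\section{Proofs of Section \ref{sec:appl}}\label{app:reg}

We fix a solution of \eqref{eq:system} and put $\kappa=\min_i\kappa_i$. The letters
$\varphi$ and $U$ stand for any of the $\varphi_i$ and $U_{kl}$, and maxima are taken
over all these functions. Constants may depend on the solution.

Since $\varphi_k\varphi_l\in L^1\cap L^3$, the functions $U$ are continuous and tend to
zero at infinity. By Hardy's inequality $V\varphi\in L^2$, so $\varphi\in H^2$. Hence
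$\varphi$ is also continuous and tends to zero. Together with
$-\Delta U_{kl}=4\pi\varphi_k\varphi_l$, interior elliptic regularity shows that
$\varphi$ and $U$ are smooth on $\{\varrho>0\}$. For large $|x|$, the sum
$\Phi=\sum_i\varphi_i^2$ satisfies
$\Delta\Phi\ge2\sum_i\varphi_i\Delta\varphi_i\ge\kappa^2\Phi$. Comparison with a multiple
of $e^{-\kappa|x|}$ gives
\begin{equation}\label{eq:decay}
|\varphi|\le Ce^{-\kappa\varrho/2},\qquad |U|\le C .
\end{equation}

\subsection{Weighted analyticity up to infinity}

\begin{lemma}\label{lem:analytic}
There are $C,A_1>0$ such that, for all $\nu\in\N_0^3$ and all points with $\varrho>0$,
\[
e^{\kappa\varrho/8}|\partial^\nu\varphi|+|\partial^\nu U|
\le CA_1^{|\nu|}|\nu|!\,\varrho^{-|\nu|}.
\]
\end{lemma}

\begin{proof}
Fix $x_0$. Let $\sigma=\varrho(x_0)/2$, let $B$ be the ball of radius $\sigma$ about
$x_0$, and put $d(x)=\sigma-|x-x_0|$. On $B$ we have $\varrho\ge\sigma$. Define
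\[
[f]_k=\max_{|\nu|=k}\sup_B d^k|\partial^\nu f|,\qquad\text{so that}\qquad
[fg]_k\le\sum_{j=0}^k\binom kj[f]_j[g]_{k-j}.
\]
On a ball of radius $h$ about $x$, the interior gradient estimate \cite[\S3.4]{GT} states
that $|\nabla f(x)|\le C(h^{-1}\sup|f|+h\sup|\Delta f|)$. We apply it to the derivatives
of order $k$, with $h=d(x)/\mu$ and $\mu\ge k+2$. On that ball $d^{-k}\le e\,d(x)^{-k}$.
Therefore
\begin{equation}\label{eq:step}
[f]_{k+1}\le C_1\big(\mu[f]_k+\sigma^2\mu^{-1}[\Delta f]_k\big),
\end{equation}
with an absolute constant $C_1$. Cauchy's estimates give
$[V]_k\le C^{k+1}k!/\sigma$.

For $n\in\N$ consider the polynomials with nonnegative coefficients
\[
\mathsf a(t)=\sum_{k\le n}\max[\varphi]_k\frac{t^k}{k!},\qquad
\mathsf b(t)=\sum_{k\le n}\max[U]_k\frac{t^k}{k!}.
\]
Use \eqref{eq:step} for $\varphi$ with $\mu=k+2+\sigma$, so that $\sigma^2/\mu\le\sigma$,
and for $U$ with $\mu=k+2$. Insert the equations for $\Delta\varphi$ and $\Delta U$,
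multiply by $t^k/k!$, and sum over $k<n$. For $0\le t\le t_1$, with $t_1$ so small that
$\sigma\sum_k[V]_kt^k/k!\le C$, we obtain
\[
\mathsf a'\le C_1t\,\mathsf a'+C(1+\sigma)(1+\mathsf b)\,\mathsf a,\qquad
\mathsf b'\le C_1t\,\mathsf b'+C(\mathsf b+\sigma^2\mathsf a^2).
\]
We may assume $t_1\le1/(2C_1)$. With \eqref{eq:decay}, this gives on $[0,t_1]$
\[
\mathsf a'\le C_2(1+\sigma)(1+\mathsf b)\,\mathsf a,\quad
\mathsf b'\le C_2(\mathsf b+\sigma^2\mathsf a^2),\quad
\mathsf a(0)\le C_3e^{-\kappa\sigma/2},\quad \mathsf b(0)\le C_3 .
\]
None of $t_1,C_2,C_3$ depends on $x_0$ or $n$.

Choose $t_0\in(0,t_1]$ with $C_2(C_3+2)t_0\le\kappa/4$. As long as $t\le t_0$ and
$\mathsf b\le C_3+1$, Gronwall's inequality gives
$\mathsf a\le C_3e^{\kappa/4}e^{-\kappa\sigma/4}$. Then $\sigma^2\mathsf a^2$ is bounded
uniformly in $\sigma$, and so $\mathsf b'\le C_4$ with $C_4$ independent of $x_0$, $n$
and $t_0$. If in addition $t_0<1/C_4$, then $\mathsf b$ cannot reach $C_3+1$ on
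$[0,t_0]$, and both bounds hold at $t_0$. Since $n$ is arbitrary and
$d(x_0)=\varrho(x_0)/2$, the lemma follows with $A_1=2/t_0$.
\end{proof}

\subsection{Decay of high angular momenta}

\begin{lemma}\label{lem:angular}
For each nucleus $R_a$ there are $0<r_0\le1\le r_\infty$ and $C>0$ such that, for all
$\ell\in\N_0$,
\[
\|\Pi_\ell\,\varphi(R_a+r\,\cdot)\|_{L^2(\Sph)}\le C\sqrt{2\ell+1}\,
\begin{cases}(r/r_0)^{\ell/2},&0<r\le r_0,\\ (r_\infty/r)^{\ell/2},&r\ge r_\infty.
\end{cases}
\]
\end{lemma}

\begin{proof}
Let $R_a=0$ and $r=|x|$. We treat together the \emph{inner case}
$\Omega=\{0<r\le r_0\}$, $s=r/r_0$, and the \emph{outer case}
$\Omega=\{r\ge r_\infty\}$, $s=r_\infty/r$. We require $2r_0\le|R_b|\le r_\infty/2$ for
all $b\ne a$. Then $\varrho\ge r/2$ on $\Omega$.

\emph{Step 1: weighted norms.} Fix an axis through the origin, and let $T_\vartheta$ be
the rotation about it by the angle $\vartheta$. All constants will be independent of the
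axis. For $m\in\Z$ and $0<\tau\le1$ define
\[
f^{(m)}(x)=\frac1{2\pi}\int_0^{2\pi}f(T_\vartheta x)e^{-im\vartheta}d\vartheta,\qquad
\omega_m=\max\{s^{|m|/2},\tau\},\qquad
\|f\|_\tau=\sum_m\sup_\Omega\frac{|f^{(m)}|}{\omega_m}.
\]
The modes of a product are given by convolution, and
$\omega_m\omega_{m'}\le\omega_{m+m'}$. Hence $\|fg\|_\tau\le\|f\|_\tau\|g\|_\tau$. For
$\tau\le\tau'$ we have $\|f\|_{\tau'}\le\|f\|_\tau\le(\tau'/\tau)\|f\|_{\tau'}$. So if
$\|f\|_1$ is finite, then $\|f\|_\tau$ is finite and continuous in $\tau$.

By Lemma \ref{lem:analytic}, the derivatives of order at most two in $\vartheta$ of
$\varphi$ and $U$ are bounded on $\Omega$, uniformly in $r_0$ and $r_\infty$. In the outer
case the same holds for $r\varphi$. The $m$-th modes of these functions are thus at most
$C/(1+m^2)$. Put
\[
y(\tau)=\max\|\varphi\|_\tau\ \text{ (inner case)},\qquad
y(\tau)=\max\|r\varphi\|_\tau\ \text{ (outer case)},\qquad z(\tau)=\max\|U\|_\tau .
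\]
Then $y(1),z(1)\le\beta$ for some $\beta>0$. In the inner case $\beta$ is independent of
$r_0$. In the outer case $r\varphi$ and $U$ vanish at infinity, so by dominated
convergence we can take $\beta\to0$ as $r_\infty\to\infty$.

For $b\ne a$, let $r_<$ and $r_>$ be the smaller and the larger of $r$ and $|R_b|$, so
that $r_</r_>\le s/2$ on $\Omega$. In the Legendre expansion of $1/|x-R_b|$, the term of
degree $\ell$ is bounded by $r_<^\ell/r_>^{\ell+1}$ and has only modes $|m|\le\ell$. The
$m$-th mode of $1/|x-R_b|$ is therefore at most $2r_>^{-1}(s/2)^{|m|}$. The potential of
the nucleus $a$ is radial. Hence, uniformly in $\tau$,
\begin{equation}\label{eq:Vnorm}
\|r^2V\|_\tau\le Cr_0\ \text{ (inner case)},\qquad
\|V\|_\tau\le C/r_\infty\ \text{ (outer case)}.
\end{equation}

\emph{Step 2: comparison.} Let $f$ be smooth and bounded on $\Omega$, and in the outer
case let $f\to0$ at infinity. We claim that
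\begin{align}
\|f\|_\tau&\le2\|f\|_1+8\|r^2\Delta f\|_\tau&&\text{(both cases)},\label{eq:comp1}\\
\|rf\|_\tau&\le2\|rf\|_1+2\kappa_i^{-2}\|r(-\Delta+\kappa_i^2)f\|_\tau
&&\text{(outer case)}.\label{eq:comp2}
\end{align}
We may assume that the right-hand sides are finite, and we estimate each mode. The mode
$m=0$ is covered by the first term on the right, since $\omega_0=1$. Let $m\ne0$ and
$g=f^{(m)}$. Then $g$ vanishes on the axis. Where $g\ne0$, the azimuthal component of
$\nabla g$ has modulus at least $|m||g|/r$, while that of $\nabla|g|$ is zero. From
$|g|\Delta|g|=\operatorname{Re}(\bar g\Delta g)+|\nabla g|^2-|\nabla|g||^2$ we obtain, for
every $k\ge0$,
\[
\mathcal D|g|\le|(-\Delta+k^2)g|\quad\text{where }g\ne0,\qquad
\mathcal D:=-\Delta+\frac{m^2}{r^2}+k^2 .
\]
Suppose that $\Psi\ge0$ is smooth, that $\mathcal D\Psi\ge|(-\Delta+k^2)g|$ on $\Omega$,
and that $\Psi\ge|g|$ on the sphere $s=1$. Then $|g|\le\Psi$ on $\Omega$. Indeed, for
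$\eta>0$ the function $|g|-\Psi-\eta/r$ is negative on that sphere and has nonpositive
upper limit as $s\to0$. At a positive interior maximum its image under $\mathcal D$ would
be positive, which contradicts the inequalities above.

Put $\mu=|m|/2$. Since $\Delta r^t=t(t+1)r^{t-2}$ and $m^2-\mu(\mu+1)\ge1/4$,
\[
\Big(-\Delta+\frac{m^2}{r^2}\Big)(s^\mu+\tau)\ge\frac{\omega_m}{4r^2},
\qquad\text{and in the outer case}\qquad
\Big(-\Delta+\frac{m^2}{r^2}\Big)\frac{s^\mu+\tau}r\ge0 .
\]
We can therefore use the barriers
\begin{align*}
\Psi&=\Big(\sup_\Omega|g|+4\sup_\Omega\frac{r^2|\Delta g|}{\omega_m}\Big)(s^\mu+\tau)
&&\text{for }k=0,\\
\Psi&=\Big(\sup_\Omega r|g|
+\kappa_i^{-2}\sup_\Omega\frac{r|(-\Delta+\kappa_i^2)g|}{\omega_m}\Big)\frac{s^\mu+\tau}r
&&\text{for }k=\kappa_i .
\end{align*}
As $s^\mu+\tau\le2\omega_m$ and $\Delta$ commutes with taking modes, summation over $m$
proves \eqref{eq:comp1} and \eqref{eq:comp2}.

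\emph{Step 3: continuation in $\tau$.} Apply \eqref{eq:comp1} to $U$ in both cases and to
$\varphi$ in the inner case. Apply \eqref{eq:comp2} to $\varphi_i$ in the outer case. The
equations and \eqref{eq:Vnorm} give, with $C$ independent of $\tau,r_0,r_\infty$,
\begin{align*}
y&\le2\beta+Cr_0(1+z)\,y,& z&\le2\beta+Cr_0^2\,y^2&&\text{(inner case)},\\
y&\le2\beta+C(r_\infty^{-1}+z)\,y,& z&\le2\beta+Cy^2&&\text{(outer case)}.
\end{align*}
Fix $r_0$ small and $r_\infty$ large, recalling that $\beta\to0$ in the outer case. Then
$\max\{y,z\}\le4\beta$ implies $\max\{y,z\}\le3\beta$. The latter bound holds at
$\tau=1$, so by continuity it holds for all $\tau\in(0,1]$. Letting $\tau\to0$, we find
\begin{equation}\label{eq:modes}
|\varphi^{(m)}|\le3\beta\,s^{|m|/2}\quad\text{on }\Omega,
\text{ for every $m$ and every axis.}
\end{equation}

\emph{Step 4: spherical harmonics.} Let $Y$ be the harmonic $(x_1+ix_2)^\ell$, normalized
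in $L^2(\Sph)$, and let $f=\varphi(r\,\cdot)$. For $O\in SO(3)$, the function $Y\circ O$
is a pure mode of order $\ell$ about some axis. So \eqref{eq:modes} gives
$|\langle f,Y\circ O\rangle|\le Cs^{\ell/2}$. By Schur's orthogonality relations,
\[
\|\Pi_\ell f\|_{L^2(\Sph)}^2=(2\ell+1)\int_{SO(3)}|\langle f,Y\circ O\rangle|^2\,dO
\le C(2\ell+1)s^\ell .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:reg}}

Choose $A\ge\max\{1,A_1,8/\kappa,3/r_0,3r_\infty\}$ for the radii of all nuclei. Lemma
\ref{lem:analytic} gives \eqref{eq:A1}. Since $2\ell+1\le3^\ell$, Lemma \ref{lem:angular}
gives \eqref{eq:A2} for $r\le r_0$ and for $r\ge r_\infty$. For $r_0\le r\le r_\infty$ we
have $A\min\{r,1/r\}\ge1$, and \eqref{eq:A2} follows from the boundedness of $\varphi$.
\qed

\begin{thebibliography}{99}\small

\bibitem{BCS} M.~Bachmayr, H.~Chen, and R.~Schneider.
Error estimates for Hermite and even-tempered Gaussian approximations in quantum
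chemistry. \emph{Numer. Math.}, 128:137--165, 2014.

\bibitem{Boys} S.~F. Boys.
Electronic wave functions I. A general method of calculation for the stationary states of
any molecular system. \emph{Proc. R. Soc. Lond. A}, 200:542--554, 1950.

\bibitem{Braess} D.~Braess.
Asymptotics for the approximation of wave functions by exponential sums.
\emph{J. Approx. Theory}, 83:93--103, 1995.

\bibitem{CN} M.~Cappiello and F.~Nicola.
Holomorphic extension of solutions of semilinear elliptic equations.
\emph{Nonlinear Anal.}, 74:2663--2681, 2011.

\bibitem{Dunning} T.~H. Dunning, Jr.
Gaussian basis sets for use in correlated molecular calculations. I.
\emph{J. Chem. Phys.}, 90:1007--1023, 1989.

\bibitem{Feller} D.~Feller.
Application of systematic sequences of wave functions to the water dimer.
\emph{J. Chem. Phys.}, 96:6104--6114, 1992.

\bibitem{FR} D.~F. Feller and K.~Ruedenberg.
Systematic approach to extended even-tempered orbital bases for atomic and molecular
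calculations. \emph{Theor. Chim. Acta}, 52:231--251, 1979.

\bibitem{FHHS} S.~Fournais, M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof, and
T.~{\O}stergaard S{\o}rensen.
Analytic structure of solutions to multiconfiguration equations.
\emph{J. Phys. A}, 42:315208, 2009.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger.
\emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2nd edition,
1983.

\bibitem{Halkier} A.~Halkier, T.~Helgaker, P.~J{\o}rgensen, W.~Klopper, and J.~Olsen.
Basis-set convergence of the energy in molecular Hartree--Fock calculations.
\emph{Chem. Phys. Lett.}, 302:437--446, 1999.

\bibitem{HJO} T.~Helgaker, P.~J{\o}rgensen, and J.~Olsen.
\emph{Molecular Electronic-Structure Theory}. Wiley, 2000.

\bibitem{Hormander} L.~H\"ormander.
\emph{The Analysis of Linear Partial Differential Operators I}. Springer, 1983.

\bibitem{Jensen} F.~Jensen.
The basis set convergence of the Hartree--Fock energy for $\mathrm H_2$.
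\emph{J. Chem. Phys.}, 110:6601--6605, 1999.

\bibitem{KB} B.~Klahn and W.~A. Bingel.
The convergence of the Rayleigh--Ritz method in quantum chemistry. I, II.
\emph{Theor. Chim. Acta}, 44:9--43, 1977.

\bibitem{Kutzelnigg} W.~Kutzelnigg.
Theory of the expansion of wave functions in a Gaussian basis.
\emph{Int. J. Quantum Chem.}, 51:447--463, 1994.

\bibitem{Lewin} M.~Lewin.
Solutions of the multiconfiguration equations in quantum chemistry.
\emph{Arch. Ration. Mech. Anal.}, 171:83--114, 2004.

\bibitem{LS} E.~H. Lieb and B.~Simon.
The Hartree--Fock theory for Coulomb systems.
\emph{Comm. Math. Phys.}, 53:185--194, 1977.

\bibitem{Lions} P.-L. Lions.
Solutions of Hartree--Fock equations for Coulomb systems.
\emph{Comm. Math. Phys.}, 109:33--97, 1987.

\bibitem{Loj} S.~{\L}ojasiewicz.
Sur le probl\`eme de la division. \emph{Studia Math.}, 18:87--136, 1959.

\bibitem{MM19} Y.~Maday and C.~Marcati.
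Regularity and $hp$ discontinuous Galerkin finite element approximation of linear
elliptic eigenvalue problems with singular potentials. arXiv:1810.09010.

\bibitem{MM20} Y.~Maday and C.~Marcati.
Weighted analyticity of Hartree--Fock eigenfunctions. arXiv:2010.06923.

\bibitem{MOPS} C.~Marcati, J.~A.~A. Opschoor, P.~C. Petersen, and Ch.~Schwab.
Exponential ReLU neural network approximation rates for point and edge singularities.
\emph{Found. Comput. Math.}, 23:1043--1127, 2023. arXiv:2010.12217.

\bibitem{MN} C.~B. Morrey, Jr. and L.~Nirenberg.
On the analyticity of the solutions of linear elliptic systems of partial differential
equations. \emph{Comm. Pure Appl. Math.}, 10:271--290, 1957.

\bibitem{SY} S.~Scholz and H.~Yserentant.
On the approximation of electronic wavefunctions by anisotropic Gauss and Gauss--Hermite
functions. \emph{Numer. Math.}, 136:841--874, 2017. arXiv:1612.00360.

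\bibitem{Shaw} R.~A. Shaw.
The completeness properties of Gaussian-type orbitals in quantum chemistry.
\emph{Int. J. Quantum Chem.}, 120:e26264, 2020.

\bibitem{Simon} L.~Simon.
Asymptotics for a class of non-linear evolution equations, with applications to geometric
problems. \emph{Ann. of Math.}, 118:525--571, 1983.

\bibitem{Szego} G.~Szeg\H{o}.
\emph{Orthogonal Polynomials}. Amer. Math. Soc., 4th edition, 1975.

\end{thebibliography}
\end{document}
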